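\documentclass[11pt,reqno]{amsart}
\usepackage[margin=3.2cm]{geometry}
\usepackage{amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\ep}{\varepsilon}
\newcommand{\en}{\mathbf e}
\newcommand{\F}{\mathcal F}
\newcommand{\E}{\mathcal E}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\begin{document}

\title[Neumann eigenfunctions of rough planar domains]{Sharp non-concentration and restriction bounds for Neumann eigenfunctions of planar domains of finite total curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain whose unit normal has bounded variation. Every bounded convex domain is of this kind, and so is every piecewise smooth domain without cusps. For $L^2$-normalized Neumann eigenfunctions with eigenvalue $\lambda^2\ge1$, and also for spectral clusters, we prove (Theorem \ref{T:mass}) that
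$$\|\phi_\lambda\|^2_{L^2(B(p,r)\cap\Omega)}\le Cr\quad\text{for all }p\in\overline\Omega,\ r>0,\qquad \|\phi_\lambda\|_{L^\infty(\Omega)}\le C\lambda^{1/2}.$$
We deduce (Theorem \ref{T:trace}) that the boundary values are $O(\lambda^{1/3})$ in $L^2(\p\Omega)$ and $O(\lambda^{1/4})$ in $L^2$ of any flat edge, with no $\epsilon$-loss and no condition on the corners. The curvature hypothesis cannot be dropped: for each $\alpha<1/2$ we construct a $C^{1,\alpha}$ domain on which a sequence of Neumann eigenfunctions has asymptotically all of its mass in polynomially shrinking balls about one boundary point (Theorem \ref{T:counter}).
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Non-concentration estimates}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain with outer unit normal $\nu$. We say that $\Omega$ has \emph{finite total curvature} if, on each component of $\p\Omega$, the normal agrees almost everywhere with a function of bounded variation of arclength. We then write $\kappa=|d\nu|$, a finite measure on $\p\Omega$. Every bounded convex domain has finite total curvature, even if its corners are dense. So does every piecewise $C^{1,1}$ domain with angles in $(0,2\pi)$, convex or not.

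On a closed manifold, a normalized eigenfunction with eigenvalue $h^{-2}$ has mass $O(r)$ in any ball of radius $r\ge h$; see Sogge \cite{So}. Christianson and Toth \cite{CT1,CT2} proved this for Neumann eigenfunctions of convex, piecewise $C^\infty$ planar domains, for radii $r=h^\delta$ with $\delta<1$. In \cite{CT3} they reached $r\ge Ch$ on manifolds of dimension $n\geq3$ with smooth boundary. The estimate at $r=h$ is essentially the sup-norm bound $O(h^{-(n-1)/2})$. That bound is known for smooth boundaries \cite{Gr,SS}, for polygons \cite{BFM} and for Lipschitz metrics \cite{KST}. None of these results applies to a general convex domain.

We work with quasimodes. Let $0<h\le1$, and let $u$ in the domain of the Neumann Laplacian satisfy
\begin{equation}\label{qm}
(h^2\Delta+1)u=hf,\qquad \p_\nu u|_{\p\Omega}=0,\qquad \|u\|_{L^2(\Omega)}+\|f\|_{L^2(\Omega)}\le1 .
\end{equation}
This covers normalized eigenfunctions with eigenvalue $\lambda^2=h^{-2}$. Up to a factor $4$, it also covers normalized sums of eigenfunctions with frequencies in $[\lambda,\lambda+1]$.

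\begin{theorem}\label{T:mass}
Let $\Omega\subset\R^2$ be a bounded Lipschitz domain of finite total curvature, for instance any bounded convex domain. There is $C=C(\Omega)$ such that every solution of \eqref{qm} satisfies
\begin{equation}\label{main}
\|u\|^2_{L^2(B(p,r)\cap\Omega)}\le Cr\qquad\text{for all }p\in\overline\Omega\text{ and }r>0,
\end{equation}
and $\|u\|_{L^\infty(\Omega)}\le Ch^{-1/2}$.
\end{theorem}

\begin{remark}
The radial eigenfunctions of a disc or a circular sector saturate the sup-norm bound, and they saturate \eqref{main} for all $h\le r\le1$. By duality, the sup-norm bound gives $\sum_{\lambda_j\in[\lambda,\lambda+1]}|\phi_j(z)|^2\le C\lambda$ for an orthonormal eigenbasis. Hence each such window contains $O(\lambda)$ frequencies.
\end{remark}

\subsection{Restriction bounds along boundary arcs}
For smooth boundaries, Tataru \cite{Ta} proved that Neumann eigenfunctions are $O(h^{-1/3})$ in $L^2(\p\Omega)$. On interior geodesics, Burq, G\'erard and Tzvetkov \cite{BGT} obtained $O(h^{-1/4})$. The second theorem of \cite{CT1} gives $O(h^{-1/4-\epsilon})$ on a flat edge of a convex, piecewise smooth domain, provided that certain reflected rays miss the corners. That paper also reports an unpublished argument of Blair which removes the $\epsilon$ for polygons. The next theorem contains these planar boundary estimates.

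\begin{theorem}\label{T:trace}
Let $\Omega$ be as in Theorem \ref{T:mass}. There is $C=C(\Omega)$ such that, for every solution of \eqref{qm} and every open arc $\Gamma\subset\p\Omega$, of length $|\Gamma|$,
\begin{equation}\label{trace}
\|u\|^2_{L^2(\Gamma)}\le C\Big(\frac{|\Gamma|}{h}\Big)^{1/2}+C\,\kappa(\Gamma)^{1/3}\Big(\frac{|\Gamma|}{h}\Big)^{2/3}.
\end{equation}
In particular $\|u\|_{L^2(\p\Omega)}\le Ch^{-1/3}$, and $\|u\|_{L^2(\Gamma)}\le Ch^{-1/4}$ on any flat edge $\Gamma$, up to its endpoints.
\end{theorem}

\begin{remark}
Both exponents are optimal. Whispering gallery modes of the disc attain $h^{-1/3}$. On the square $(0,\pi)^2$, the clusters $\cos(nx)\sum_{0\le j\le\sqrt n}\cos(jy)$, once normalized, attain $h^{-1/4}$ on the edge $y=0$, with $h=1/n$.
\end{remark}

\subsection{Concentration on rougher domains}
With Dirichlet conditions, \eqref{main} holds on every Lipschitz domain (Remark \ref{R:dir}). With Neumann conditions this is false, even for individual eigenfunctions of a $C^1$ domain.

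\begin{theorem}\label{T:counter}
Let $0<\alpha<1/2$ and $0<\delta<1-2\alpha$. There are a bounded, simply connected $C^{1,\alpha}$ domain $\Omega\subset\R^2$, smooth away from one point $p_0\in\p\Omega$, and normalized Neumann eigenfunctions $\phi_k$ with eigenvalues $\lambda_k^2\to\infty$, such that
$$\|\phi_k\|_{L^2(B(p_0,\lambda_k^{-\delta})\cap\Omega)}\longrightarrow1 .$$
\end{theorem}

Here $\|\phi_k\|_{L^\infty}\ge c\lambda_k^\delta$, and $\delta$ can be as close to $1$ as we wish. Concentration caused by rough \emph{coefficients} is known \cite{CZ,KST}; in Theorem \ref{T:counter} the operator is the flat Laplacian. We do not settle the case of $C^{1,\alpha}$ boundaries with $1/2\le\alpha<1$, nor that of general convex domains in dimension $n\ge3$.

Theorems \ref{T:mass}, \ref{T:trace} and \ref{T:counter} are proved in Sections \ref{S:mass}, \ref{S:trace} and \ref{S:counter}. We write $z=(x,y)$, and we fix a smooth $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and supported in $[0,2)$. We set $\chi_{p,r}(z)=\chi(|z-p|/r)$. Integrals over balls are taken over their intersection with the domain. In Sections \ref{S:mass} and \ref{S:trace}, $C$ depends only on $\Omega$, and we may assume that $u$ is real.

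\section{Non-concentration in shrinking balls}\label{S:mass}

We first describe the idea. As in \cite{CT1}, the argument is stationary and rests on a Rellich identity. We use the radial multiplier of Morawetz \cite{Mo}, regularized at the centre in the spirit of \cite{PV}. Centred at $q\in\p\Omega$, it bounds the mass near $q$ up to the boundary integral of
$$P=\tfrac12\big(u^2-|h\p_su|^2\big)$$
against a weight of the form $(z-q)\cdot\nu/|z-q|$. Here $s$ is arclength. The function $P$ has no sign, and the boundary is too rough for the multiplier to be made tangent to it by a Lipschitz correction.

Instead we estimate the \emph{primitive} of $P\nu$ along the boundary. A second multiplier shows that this primitive is controlled by the interior terms of the Morawetz estimate. On the other hand, the total variation of the weight is bounded by the curvature of a \emph{punctured} neighbourhood of $q$, which is small. The two estimates then close.

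\subsection{Preliminaries}
Since $\Omega$ is Lipschitz, there are $R_1\in(0,1]$ and $C_0\ge2$ with the following property. If $\gamma$ is the arclength parametrization with $\gamma(0)=q\in\p\Omega$, then for $R\le R_1$ and $|s|,|s'|\le C_0R_1$,
\begin{equation}\label{chord}
\p\Omega\cap B(q,2R)\subset\gamma\big((-C_0R,C_0R)\big),\qquad|\gamma(s)-\gamma(s')|\ge|s-s'|/C_0 .
\end{equation}
The next lemma is elementary; estimates of this kind go back to Radon \cite{Ra}.

\begin{lemma}\label{L:geom}
Let $\gamma(J)$ be an open boundary arc, with $0\in J$. Put $\theta=\kappa(\gamma(J\setminus\{0\}))$ and $b(s)=(\gamma(s)-\gamma(0))\cdot\nu(\gamma(s))$. Then
$$|b(s)|\le\theta|s|,\qquad\int_{J\setminus\{0\}}\frac{|db|}{|s|}\le\theta,\qquad\int_J\frac{|b(s)|}{s^2}\,ds\le\theta .$$
\end{lemma}

\begin{proof}
Since $\gamma'\cdot\nu=0$, we have $db=(\gamma-\gamma(0))\cdot d\nu$, so $|db|\le|s|\,d\kappa$. Also $b(0\pm)=0$. The first two bounds follow, and the third follows by Fubini's theorem.
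\end{proof}

Set
$$\en=|h\nabla u|^2+u^2,\qquad L=|h\nabla u|^2-u^2,\qquad T=h\nabla u\otimes h\nabla u-\tfrac12L\,\mathrm{Id}.$$
By \eqref{qm}, $\|h\nabla u\|_{L^2}\le1$, $\int_\Omega\en\le2$ and $\Div T=hf\nabla u$. For Lipschitz vector fields $X$ we have the Rellich identity
\begin{equation}\label{rellich}
\int_\Omega T:DX+\int_\Omega f\,X\cdot h\nabla u=\int_{\p\Omega}P\,X\cdot\nu\,ds ,
\end{equation}
where $T:DX=\sum T_{ij}\p_iX_j$. The second term is at most $\|X\|_{L^\infty}$ in absolute value.

The identity is valid on any bounded Lipschitz domain. Indeed, if $u\in H^1(\Omega)$, $\Delta u\in L^2(\Omega)$ and $\p_\nu u\in L^2(\p\Omega)$, then $u|_{\p\Omega}\in H^1(\p\Omega)$ by a theorem of Ne\v cas \cite[Theorem 4.24]{McL}. Functions smooth on $\overline\Omega$ are dense for the sum of these four norms \cite[Appendix A]{MS}, and for them one applies the divergence theorem. In particular $P\in L^1(\p\Omega)$.

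Testing \eqref{qm} against $wu$, with $w$ Lipschitz, gives
\begin{equation}\label{lagr}
\int_\Omega wL=-h\int_\Omega\big(u\,\nabla w\cdot h\nabla u+wfu\big).
\end{equation}

Let $N\ge1$ be a parameter to be chosen later, and let $\rho=Nh$. \emph{Until $N$ is chosen, constants do not depend on it.} Put $\sigma_{p,r}(z)=(|z-p|^2+r^2)^{1/2}$ and $\xi\wedge\eta=\xi_1\eta_2-\xi_2\eta_1$, and define
\begin{align*}
m(p,r)&=\frac1r\int_{B(p,r)}\en,& M&=\sup_{p\in\overline\Omega,\ r\ge\rho}m(p,r),\\
A(q)&=\int_\Omega\frac{|(z-q)\wedge h\nabla u|^2}{\sigma_{q,\rho}^3},& A&=\sup_{q\in\p\Omega}A(q),
\end{align*}
and
$$\F=\sup\Big\{\Big|\int_\Gamma P\nu\,ds\Big|:\ \Gamma\subset\p\Omega\text{ an arc}\Big\}.$$
These quantities are finite for each $u$. Summing over dyadic annuli gives
\begin{equation}\label{dyadic}
\int_\Omega\sigma_{p,r}^{-k}\,\en\le CMr^{1-k},\qquad k=2,3,\quad p\in\overline\Omega,\quad r\ge\rho .
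\end{equation}
Hence, by \eqref{lagr}, for such $p$ and $r$,
\begin{equation}\label{lagr2}
|w|\le C\sigma_{p,r}^{-1},\quad|\nabla w|\le C\sigma_{p,r}^{-2}\quad\Longrightarrow\quad\Big|\int_\Omega wL\Big|\le C\Big(1+\frac MN\Big).
\end{equation}

\subsection{The radial multiplier}
Define
$$I(p,r,R)=\int_{\p\Omega}P\,\chi_{p,R}\,\frac{(z-p)\cdot\nu}{\sigma_{p,r}}\,ds .$$

\begin{lemma}\label{L:mor}
For $p\in\overline\Omega$ and $\rho\le r\le R/2$,
$$m(p,r)+\int_{B(p,R)}\frac{|(z-p)\wedge h\nabla u|^2}{\sigma_{p,r}^3}\le C\Big(|I(p,r,R)|+m(p,2R)+1+\frac MN\Big).$$
\end{lemma}

\begin{proof}
Write $\sigma=\sigma_{p,r}$ and use $X=\chi_{p,R}\nabla\sigma$ in \eqref{rellich}. The boundary term is $I(p,r,R)$, and
$$T:DX=\chi_{p,R}\,D^2\sigma(h\nabla u,h\nabla u)-\tfrac12\chi_{p,R}(\Delta\sigma)L+T(\nabla\sigma,\nabla\chi_{p,R}).$$
The integral of the second term is covered by \eqref{lagr2}, and that of the third is $O(m(p,2R))$. Since
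$$D^2\sigma(\xi,\xi)=\sigma^{-3}\big(r^2|\xi|^2+|(z-p)\wedge\xi|^2\big),$$
we obtain the stated bound for the angular term and for $r^{-1}\int_{B(p,2r)}|h\nabla u|^2$. Finally $\en=2|h\nabla u|^2-L$, and \eqref{lagr2} with $w=r^{-1}\chi_{p,r}$ gives the bound for $m(p,r)$.
\end{proof}

\begin{lemma}\label{L:small}
If $q\in\p\Omega$, $r\le R\le R_1$ and $\kappa(B(q,C_0R)\setminus\{q\})\le\ep$, then $|I(q,r,R)|\le C\ep\F$.
\end{lemma}

\begin{proof}
Let $\gamma(0)=q$ and $J=(-C_0R,C_0R)$. By \eqref{chord}, $I(q,r,R)=\int_JPa\,ds$, where $a=bw$, $b$ is as in Lemma \ref{L:geom}, and $w=(\chi_{q,R}/\sigma_{q,r})\circ\gamma$ has compact support in $J$. Also $|w|\le C/|s|$ and $|w'|\le C/s^2$, and $a$ is continuous at $0$. Lemma \ref{L:geom} therefore gives $\sup|a|+\Var a\le C\ep$, and so
$$\Var(a\nu)\le\Var a+\kappa(\p\Omega)\sup|a|\le C\ep .$$
Write $Pa=(a\nu)\cdot(P\nu)$ and integrate by parts against the primitive of $P\nu$, which is continuous and bounded by $\F$.
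\end{proof}

\subsection{The boundary flux}

\begin{lemma}\label{L:flux}
$\F\le C(A+NM+1)$.
\end{lemma}

\begin{proof}
Cover $\p\Omega$ by finitely many charts in which, after a rigid motion, $\Omega=\{y>g(x)\}$ with $|g'|\le\Lambda$. It suffices to treat an arc on which a fixed smooth cutoff $\zeta\geq0$, supported in one chart, equals $1$. Let $q=(x_q,y_q)$ be an endpoint of the arc and $v$ a unit vector. We show that
\begin{equation}\label{half}
\Big|\int_{\p\Omega\cap\{x>x_q\}}\zeta P\,v\cdot\nu\,ds\Big|\le C(A+NM+1).
\end{equation}
The lemma follows by subtracting these integrals for the two endpoints.

Fix $\vartheta\in C^\infty(\R^2\setminus\{0\})$, homogeneous of degree $0$, equal to $1$ near $\{|y|\le\Lambda x\}$ and to $0$ near $\{|y|\le-\Lambda x\}$. Let
$$\psi(z)=\vartheta(z-q)\,v\cdot(z-q),\qquad X=\zeta(1-\chi_{q,\rho})\nabla\psi .$$
On the boundary, $\nabla\psi=v$ for $x>x_q$ and $\nabla\psi=0$ for $x<x_q$. By homogeneity $D^2\psi(z)$ annihilates $z-q$, so
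$$|D^2\psi(\xi,\xi)|\le C|z-q|^{-3}\,|(z-q)\wedge\xi|^2 .$$
Expand $T:DX$ as in Lemma \ref{L:mor}. The Hessian term contributes $O(A)$. The term containing $(\Delta\psi)L$ contributes $O(1+M/N)$, by \eqref{lagr2}. The derivatives of the cutoffs contribute $O(M+1)$. Thus \eqref{rellich} gives \eqref{half} with $\zeta(1-\chi_{q,\rho})$ in place of $\zeta$.

It remains to bound $\int_{\p\Omega}\zeta\chi_{q,\rho}|P|$. Let $Y=-\zeta\chi_{q,\rho}\,\p_y$, so that $Y\cdot\nu\ge c\,\zeta\chi_{q,\rho}$ with $c>0$. Since $|P|\le u^2-P$,
$$c\int_{\p\Omega}\zeta\chi_{q,\rho}|P|\le\int_\Omega\Div(u^2Y)-\int_{\p\Omega}P\,Y\cdot\nu .$$
The first term on the right is at most $Ch^{-1}\int_{B(q,2\rho)}\en\le CNM$. The second is $O(M+1)$ by \eqref{rellich}.
\end{proof}

\subsection{Proof of Theorem \ref{T:mass}}
Let $\ep>0$ be a second parameter; the constants $C$ do not depend on it. Call the points of the finite set $\mathcal C=\{c\in\p\Omega:\kappa(\{c\})\ge\ep/2\}$ \emph{corners}. By compactness there is $R_0=R_0(\Omega,\ep)\le R_1$ such that each ball $B$ of radius $C_0R_0$ contains at most one corner and satisfies $\kappa(B\setminus\mathcal C)\le\ep$. Assume for now that $\rho\le R_0/2$, and put
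$$\E=\ep\F+\frac MN+\frac1{R_0}.$$
We shall prove that
\begin{equation}\label{claim}
M\le C\E,\qquad A\le C\E .
\end{equation}
All radii $r$ below are at least $\rho$.

\subsubsection{Analysis at corner points}
Let $c\in\mathcal C$. If $r\ge R_0/2$, then $m(c,r)\le4/R_0$. If $r\le R_0/2$, apply Lemmas \ref{L:mor} and \ref{L:small} with $R=R_0$. The part of $A(c)$ outside $B(c,R_0)$ is at most $2/R_0$. Therefore
\begin{equation}\label{corner}
m(c,r)+A(c)\le C\E .
\end{equation}

\subsubsection{Analysis at other boundary points}
Let $q\in\p\Omega\setminus\mathcal C$ and $d=\dist(q,\mathcal C)$, with $d=\infty$ if $\mathcal C$ is empty. If $d\ge C_0R_0$, the preceding argument applies to $q$ unchanged. Otherwise let $c$ be a nearest corner and $R=d/C_0$.

For $r\ge R/2$ we have $B(q,r)\subset B(c,(1+2C_0)r)$, so $m(q,r)\le C\E$ by \eqref{corner}. For $r\le R/2$ we apply Lemmas \ref{L:mor} and \ref{L:small}, which is allowed because $B(q,C_0R)$ contains no corner. The term $m(q,2R)$ has just been bounded, so again $m(q,r)\le C\E$.

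To bound $A(q)$, let $t=\max(R,2\rho)$. The integral over $B(q,t)$ is at most $C\E$. This follows from the same two lemmas if $R\ge2\rho$, and from the bound for $m(q,2\rho)$ otherwise. Outside $B(q,t)$ we have $\sigma_{c,\rho}\le C\sigma_{q,\rho}$, and
$$|(z-q)\wedge\xi|^2\le2|(z-c)\wedge\xi|^2+2d^2|\xi|^2 .$$
By \eqref{dyadic}, this region contributes at most $CA(c)+Cd^2Mt^{-2}$. As $d\le C_0t$, we conclude that $A(q)\le C(\E+M)$.

\subsubsection{Analysis at interior points}
Let $p\in\Omega$, let $q$ be a nearest boundary point, and let $d=|p-q|$. If $r\ge d/4$, then $m(p,r)\le5m(q,5r)\le C\E$. If $r<d/4$, use Lemma \ref{L:mor} with $R=d/2$. Then $I=0$ and $m(p,2R)\le2m(q,2d)\le C\E$. Thus $M\le C\E$, and \eqref{claim} follows.

\subsubsection{Choice of parameters}
Lemma \ref{L:flux} and \eqref{claim} give $\F\le CN\E$. Hence, for some $C_1=C_1(\Omega)\ge1$,
$$\E\le C_1\Big(\ep N+\frac1N\Big)\E+\frac1{R_0}.$$
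Choose $N=4C_1$ and then $\ep=(4C_1N)^{-1}$. Since $\E$ is finite, $\E\le2/R_0$, so $M$ is bounded by a constant depending only on $\Omega$. For $h\le r\le\rho$ we use $m(p,r)\le Nm(p,\rho)$. In the excluded case $\rho>R_0/2$ we have $m(p,r)\le2/h\le4N/R_0$ for all $r\geq h$. Therefore
\begin{equation}\label{energy}
\int_{B(p,r)}\en\le Cr,\qquad p\in\overline\Omega,\quad r\ge h .
\end{equation}

Finally, flatten the boundary by bi-Lipschitz maps and reflect evenly. The local boundedness estimate for divergence form equations \cite[Theorem 8.17]{GT} gives
$$\|u\|^2_{L^\infty(B(p,h))}\le Ch^{-2}\int_{B(p,Ch)}\big(u^2+|h^2\Delta u|^2\big).$$
Since $h^2\Delta u=hf-u$, the right side is at most $C/h$ by \eqref{energy}. This is the sup-norm bound, and it implies \eqref{main} for $r\le h$. \qed

\begin{remark}\label{R:dir}
With Dirichlet conditions, on any bounded Lipschitz domain, \eqref{rellich} holds with $P=\frac12|h\p_\nu u|^2\ge0$. A smooth field with $X\cdot\nu\ge1$ then gives $\int_{\p\Omega}P\le C$, so $|I|\le C$. Lemma \ref{L:mor} with $R=1$ yields $M\le C+CM/N$, and \eqref{main} follows as above.
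\end{remark}

\section{Restriction bounds: Proof of Theorem \ref{T:trace}}\label{S:trace}

Like \cite{CT1}, we use the jump relation for the double layer potential, whose kernel vanishes on a flat edge. We apply it on arcs that are short and flat enough for this operator to be a small perturbation, so no rays have to be followed. The volume term is treated by a $TT^*$ argument as in \cite{BGT}.

\subsection{Layer potentials on a nearly flat arc}

\begin{lemma}\label{L:local}
There is $c_0=c_0(\Omega)\in(0,1]$ with the following property. Let $q=\gamma(0)\in\p\Omega$, $h\le\ell\le R_1$ and $S=\gamma((-C_0\ell,C_0\ell))$. If $\kappa(S)^2\ell\le c_0h$, then
$$\int_{\p\Omega\cap B(q,\ell)}u^2\,ds\le C(\ell/h)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $\theta=\kappa(S)$, and define $k$ by $k^2=h^{-2}+i(h\ell)^{-1}$ and $\Im k>0$. The resolvent $\mathcal R=(-\Delta-k^2)^{-1}$ on $\R^2$ has kernel $G(z,z')=\frac i4H_0^{(1)}(kt)$, where $t=|z-z'|$. In the closed first quadrant, $|H_0^{(1)}(w)|\le C|w|^{-1/2}$ and $|H_1^{(1)}(w)|\le C(|w|^{-1}+|w|^{-1/2})$. By Lemma \ref{L:geom} and \eqref{chord}, for $z,z'\in S$,
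\begin{equation}\label{kernels}
|G|\le C\Big(\frac ht\Big)^{1/2},\qquad|\p_{\nu(z')}G|\le C\,\frac{|(z-z')\cdot\nu(z')|}{t^2}+\frac{C\theta}{(ht)^{1/2}} .
\end{equation}
By Schur's test, the kernel $t^{-1/2}$ defines an operator of norm at most $C\ell^{1/2}$ on $L^2(S)$.

Let $v=\chi_{q,\ell}u$, and let $F=(-\Delta-k^2)v$ in $\Omega$, extended by zero. The boundary data of $v$ are supported in $S$. Green's formula and the jump relation on Lipschitz domains \cite{Ve,McL} give, for almost every $z\in S$,
\begin{equation}\label{jump}
\tfrac12v(z)=\mathcal RF(z)+\int_SG\,\p_\nu v\,ds'-\int_S(\p_{\nu(z')}G)\,v\,ds' .
\end{equation}
We estimate the three terms in $L^2(S)$.

We have
$$-F=h^{-1}\chi_{q,\ell}f+2\nabla\chi_{q,\ell}\cdot\nabla u+u\Delta\chi_{q,\ell}+i(h\ell)^{-1}v,$$
so $\|F\|_{L^2}^2\le Ch^{-2}\ell^{-1}$ by \eqref{energy}. Let $\mathcal T:L^2(\R^2)\to L^2(S)$ be $\mathcal R$ followed by restriction to $S$. By the resolvent identity, $\mathcal T\mathcal T^*$ has kernel $\Im G/\Im k^2=h\ell\,\Im G$. Thus $\|\mathcal T\|^2\le C(h\ell)^{3/2}$, and
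$$\|\mathcal RF\|_{L^2(S)}^2\le C(\ell/h)^{1/2}.$$

Next, $\p_\nu v=u\,\p_\nu\chi_{q,\ell}$ and $|u|\le Ch^{-1/2}$, so $\|\p_\nu v\|_{L^2(S)}\le C(h\ell)^{-1/2}$. By \eqref{kernels}, the single layer term is $O(1)$.

In the double layer term, the first part of the bound in \eqref{kernels} has $ds'$-integral at most $C\theta$, by Lemma \ref{L:geom} with base point $z$. It contributes at most $C\theta h^{-1/2}$ pointwise, hence at most $C\theta(\ell/h)^{1/2}\le C$ in $L^2(S)$. The second part contributes at most $C\theta(\ell/h)^{1/2}\|v\|_{L^2(S)}$. Altogether,
$$\|v\|_{L^2(S)}\le C(\ell/h)^{1/4}+Cc_0^{1/2}\|v\|_{L^2(S)},$$
and we choose $c_0$ small enough to absorb the last term.
\end{proof}

\subsection{Estimates up to the endpoints}
Let $\Gamma'$ be an open arc with $\kappa(\Gamma')^2|\Gamma'|\le c_0h$. We claim that
\begin{equation}\label{arc}
\int_{\Gamma'}u^2\,ds\le C(|\Gamma'|/h)^{1/2}.
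\end{equation}
For $q\in\Gamma'$, let $d(q)$ be the distance along $\Gamma'$ to its nearer endpoint. Put $\ell(q)=c\,d(q)$, with $c=\min(1/C_0,R_1/|\p\Omega|)$. When $\ell(q)\ge h$, the arc $S$ of Lemma \ref{L:local} lies in $\Gamma'$, and the lemma applies.

For each $j\ge1$, the points with $\ell(q)\geq h$ and $2^{-j-1}|\Gamma'|<d(q)\le2^{-j}|\Gamma'|$ are covered by a bounded number of the balls $B(q,\ell(q))$. They contribute at most $C(2^{-j}|\Gamma'|/h)^{1/2}$, and we can sum over $j$. The points with $\ell(q)<h$ form a set of length at most $\min(|\Gamma'|,Ch)$. On this set we use $u^2\le C/h$. This proves \eqref{arc}.

\subsection{Proof of Theorem \ref{T:trace}}
Let $n$ be the least positive integer with $n^3\ge\kappa(\Gamma)^2|\Gamma|/(c_0h)$. Remove from $\Gamma$ the $n$-quantiles of arclength and of $\kappa$. What remains is a union of at most $2n$ open arcs, each of length at most $|\Gamma|/n$ and of curvature at most $\kappa(\Gamma)/n$. Each of them satisfies \eqref{arc}, so
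$$\int_\Gamma u^2\,ds\le C\big(n|\Gamma|/h\big)^{1/2}.$$
Since $n\le1+C(\kappa(\Gamma)^2|\Gamma|/h)^{1/3}$, this is \eqref{trace}. The interior of a flat edge has $\kappa(\Gamma)=0$, and each component of $\p\Omega$ is an open arc together with one point. The two special cases follow. \qed

\section{Concentration on $C^{1,\alpha}$ domains: Proof of Theorem \ref{T:counter}}\label{S:counter}

A Neumann boundary that is corrugated at half the wavelength carries a standing surface wave. By modulating the corrugation slowly, we confine this wave to a short stretch of the boundary. We prescribe the leading part of the wave and solve for the boundary, an inverse procedure familiar from trapped water waves \cite{McI}. To pass from quasimodes to eigenfunctions we vary a parameter and use the variation formula for eigenvalues, an idea used by Hassell \cite{Ha} for the stadium. In this section constants may depend on $\alpha$, $\delta$ and the integers $K,J$ below.

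\subsection{A trapped surface wave}

\begin{proposition}\label{P:trap}
Fix integers $K,J\ge1$. For small $s>0$ put $\epsilon=s^K$, $\omega^2=1-\epsilon^2$ and $\varrho=s^{-2K-2}$. There is $g\in C_0^\infty((-\varrho/2,\varrho/2))$ with $\|g\|_{C^2}\le C\epsilon$ for which the following holds. On $U=\{y>g(x)\}$ there is a nonzero $v\in H^1(U)$, supported in $B(0,\varrho)$, such that
\begin{equation}\label{weakqm}
\Big|\int_U\big(\nabla v\cdot\nabla\varphi-\omega^2v\varphi\big)\Big|\le Cs^J\|v\|_{L^2(U)}\|\varphi\|_{H^1(U)}\qquad\text{for all }\varphi\in H^1(U).
\end{equation}
\end{proposition}

\begin{proof}
\textbf{Step 1: evanescent solutions.}
Let $\mu=s^{2K+1}$, and let $t=\mu x$ be the slow variable. Let $\mathcal A$ be the space of complex polynomials in $t$ multiplied by $e^{-t^2}$. For odd $n\ge1$ and $a\in\mathcal A$, put $\Lambda_n(\xi)=((n+\mu\xi)^2-\omega^2)^{1/2}$ and
$$W_na(x,y)=\frac{e^{inx}}{2\pi}\int e^{it\xi-y\Lambda_n(\xi)}\,\chi(s^{1/2}|\xi|)\,\hat a(\xi)\,d\xi .$$
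On the support of the cutoff,
$$\Lambda_1=\epsilon\,(1+2s\xi+\epsilon^2s^2\xi^2)^{1/2}\ge\tfrac34\epsilon,\qquad\Lambda_n=\sqrt{n^2-1}+O(s)\quad(n\ge3).$$
The function $W_na$ solves $(\Delta+\omega^2)W_na=0$ exactly. Integration by parts in $\xi$ shows that $W_na$ and each of its derivatives is
\begin{equation}\label{decay}
O\big(e^{-\epsilon y/2}(1+|t|)^{-l}\big)\qquad\text{for every }l,\text{ uniformly in small $s$ and }y\ge-1 .
\end{equation}

Expanding $\Lambda_n$ in powers of $s$ shows that $\p_y^jW_na(x,0)=e^{inx}b(t)$, where $b$ has an asymptotic expansion in powers of $s$, in the Schwartz space, with coefficients in $\mathcal A$. Its leading term is $(-\epsilon)^ja$ for $n=1$, and $(-\sqrt{n^2-1})^ja$ for $n\ge3$. The operator $\p_x$ acts on $b$ as $in+\mu\p_t$.

\textbf{Step 2: solving for the boundary.}
Fix $a=e^{-t^2}$ and set
$$u=\Re\Big(W_1a+\epsilon\sum_{j=0}^{J-1}s^j\sum_{n\ge3}W_na_{n,j}\Big),\qquad g_0=\epsilon\sum_{j=0}^{J-1}s^j\Re\big(w_j(t)e^{2ix}\big).$$
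Here and below, sums over $n$ are finite and run over odd integers. The $a_{n,j}\in\mathcal A$ and the polynomials $w_j$ are to be determined, independently of $s$.

Expand $\epsilon^{-1}(u_y-g_0'u_x)|_{y=g_0}$ formally in powers of $s$, using the Taylor series at $y=0$ and Step 1. The expression is linear in $u$, so each term contains exactly one Gaussian factor. Since $g_0$ has only even harmonics, only odd harmonics occur. At $y=0$ we have $u_x=-a\sin x+O(s)$, and all $y$-derivatives of $u$ are $O(\epsilon)$. Moreover
$$\Re(2iw_je^{2ix})\sin x=\Re\big(w_j(e^{3ix}-e^{ix})\big).$$
Hence, for $0\le j<J$, the coefficient of $s^j$ is
$$a\Re\big(w_j(e^{3ix}-e^{ix})\big)-\sum_{n\ge3}\sqrt{n^2-1}\,\Re\big(a_{n,j}e^{inx}\big)+\sum_{n\ge1}\Re\big(b_{n,j}e^{inx}\big),$$
where the $b_{n,j}\in\mathcal A$ depend only on the unknowns with index less than $j$. For $j=0$, the only nonzero one is $b_{1,0}=-a$. We make this coefficient vanish by defining, inductively,
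$$w_j=\frac{b_{1,j}}a,\qquad a_{3,j}=\frac{b_{3,j}+aw_j}{\sqrt8},\qquad a_{n,j}=\frac{b_{n,j}}{\sqrt{n^2-1}}\quad(n\ge5).$$
Each $w_j$ is a polynomial, and $w_0=-1$.

\textbf{Step 3: truncation.}
Choose $\eta\in(0,1/2)$ with $\eta\deg w_j\le1$ for all $j<J$, and let $g=\chi(s^\eta|t|)\,g_0$. The functions $s^jw_j$ and their derivatives are bounded for $|t|\le2s^{-\eta}$. Thus $\|g\|_{C^2}\le C\epsilon$, and $g$ has the required support when $s$ is small.

We have
$$(u_y-g'u_x)|_{y=g}=O\big(s^J(1+|t|)^{-1}\big).$$
For $|t|\le s^{-\eta}$ this follows from Step 2 and Taylor's theorem, whose remainder is bounded by \eqref{decay}. For $|t|\ge s^{-\eta}$ it follows from \eqref{decay} alone. Hence $\|\p_\nu u\|_{L^2(\p U)}\le Cs^J\mu^{-1/2}$.

Let $v=\chi_{0,\varrho/2}\,u$. For $|t|\le1$ and $1\le y\le2$ we have $v=a\cos x+O(s)$, so $\|v\|_{L^2}\ge c\mu^{-1/2}$. Where the cutoff varies, either $|t|\ge c/s$ or $\epsilon y\ge c/s$. By \eqref{decay}, its derivatives therefore produce errors that are $O(s^\infty)$. Green's formula and the trace inequality on $U$ now give \eqref{weakqm}.
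\end{proof}

\subsection{From quasimodes to eigenfunctions}
Choose $K$ so that
$$\delta':=1-\alpha(2+2/K)>\delta,$$
and then $J\ge5K/\alpha$. For small $h$, apply Proposition \ref{P:trap} with $s=h^{\alpha/K}$. Then $\epsilon=h^\alpha$, $s^J\le h^5$ and $r:=h\varrho=h^{\delta'}$. For $1\le\tau\le2$ put
$$g_\tau(x)=\tau h\,g\Big(\frac{x-10r}{\tau h}\Big).$$
This function is supported in $[9r,11r]$. It satisfies $|g_\tau|\le Ch^{1+\alpha}$, $|g_\tau'|\le Ch^\alpha$ and $|g_\tau''|\le Ch^{\alpha-1}$, so its $C^{1,\alpha}$ norm is bounded independently of $h$.

Let $D$ be a bounded smooth domain that coincides with $\{y>0\}$ near the origin. For small $h$, let $D_\tau$ be obtained from $D$ by replacing the boundary near the origin with the graph of $g_\tau$.

\begin{lemma}\label{L:insert}
For all sufficiently small $h$, there are $\tau\in[1,2]$ and a Neumann eigenvalue $E\in[h^{-2}/8,\,2h^{-2}]$ of $D_\tau$ such that \emph{every} normalized eigenfunction $\phi$ with eigenvalue $E$ satisfies
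$$\int_{B(0,18r)}\phi^2\ge1-Ch/r .$$
\end{lemma}

\begin{proof}
Let $z_0=(10r,0)$ and $B=B(z_0,4r)$. Choose a smooth nonincreasing function $\beta$, equal to $1$ on $[0,1]$ and to $0$ on $[4,\infty)$, with $(x\beta(x))'\ge-1/2$. Put
$$\Psi_\tau(z)=z+(\tau-1)\,\beta(|z-z_0|/r)\,(z-z_0).$$
These maps are uniformly bi-Lipschitz diffeomorphisms. They dilate $B(z_0,r)$ by the factor $\tau$, are the identity outside $B$, and preserve the $x$-axis. Hence $\Psi_\tau(D_1)=D_\tau$.

The velocity field $Z=(\p_\tau\Psi_\tau)\circ\Psi_\tau^{-1}$ is radial about $z_0$ and supported in $\overline B$. The eigenvalues of the symmetric matrix $DZ$ have the form $\xi/(1+(\tau-1)\xi)$ with $-1/2\le\xi\le1$. Thus $DZ\le\tau^{-1}\mathrm{Id}$. Also $|DZ|\le C$ and $|\nabla\Div Z|\le C/r$.

Pull the Neumann form back to $D_1$ and conjugate by the square root of the Jacobian. This gives a family of forms on $H^1(D_1)$ that is analytic in $\tau$, with compact resolvents. By the Rellich--Kato theorem \cite[Chapter VII, \S\S3--4]{Ka}, the eigenvalues $E_j(\tau)$ and an orthonormal eigenbasis can be chosen analytic on $[1,2]$. Differentiating the Rayleigh quotient along a normalized branch $\phi$ with eigenvalue $E$ gives
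\begin{equation}\label{HF}
E'=-2\int_{D_\tau}DZ(\nabla\phi,\nabla\phi)+\int_{D_\tau}(\Div Z)\big(|\nabla\phi|^2-E\phi^2\big).
\end{equation}
Outside a countable set of $\tau$, branches that meet at $\tau$ coincide identically. At the remaining values of $\tau$, formula \eqref{HF} holds for every normalized element of the eigenspace.

Suppose that $E\in[h^{-2}/8,2h^{-2}]$. By \eqref{lagr} with $f=0$, the last integral in \eqref{HF} is $O(Eh/r)$. The same identity with $w=\chi_{z_0,4r}$ gives $E^{-1}\int_B|\nabla\phi|^2\le\int_{B(z_0,8r)}\phi^2+Ch/r$. Therefore
\begin{equation}\label{speed}
-\frac{\tau E'}E\le2\int_{B(0,18r)}\phi^2+C\frac hr .
\end{equation}

Let $H$ be the nonnegative Neumann Laplacian of $(\tau h)^{-1}(D_\tau-z_0)$. This domain coincides with $U$ on $B(0,2\varrho)$, so \eqref{weakqm} gives
$$\|(H+1)^{-1/2}(H-\omega^2)v\|\le Ch^5\|v\| .$$
Hence $H$ has an eigenvalue within $Ch^5$ of $\omega^2$. For the nonzero branches, set
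$$F_j(\tau)=\log\big(\tau^2h^2E_j(\tau)/\omega^2\big),\qquad\Sigma_j=\{\tau\in[1,2]:|F_j(\tau)|\le h^4\}.$$
We have just shown that the sets $\Sigma_j$ cover $[1,2]$. On $\Sigma_j$ we have $E_j\in[h^{-2}/8,2h^{-2}]$. By \eqref{HF}, $|E_j'|\le CE_j$, so $E_j(1)\le Ch^{-2}$ whenever $\Sigma_j$ is nonempty. The domain $D_1$ is bi-Lipschitz equivalent to $D$, uniformly in $h$. By min--max and Weyl's law, at most $C_Dh^{-2}$ of the sets $\Sigma_j$ are therefore nonempty.

If $F_j'\ge h$ almost everywhere on $\Sigma_j$, then integrating the derivative of $F_j$ truncated at $\pm h^4$ gives $|\Sigma_j|\le2h^3$. If this held for every $j$, the sets $\Sigma_j$ would have total measure at most $2C_Dh<1$, a contradiction. So for some $j$ we have $F_j'<h$ on a subset of $\Sigma_j$ of positive measure. Choose $\tau$ in this subset and outside the countable exceptional set. Then
$$-\tau E_j'/E_j=2-\tau F_j'>2-2h,$$
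and \eqref{speed} completes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{T:counter}}
Start from a bounded, simply connected smooth domain $D^0$ that coincides with $\{y>0\}$ near $p_0=0$. Given $D^{k-1}$, obtain $D^k$ from Lemma \ref{L:insert} with a small value $h_k$ of $h$. Write $r_k=h_k^{\delta'}$, let $g^k$ be the inserted graph, and let $E^k$ be the eigenvalue provided by the lemma. The domain $D^k$ again coincides with the half-plane near the origin. We take $h_k$ decreasing to $0$ so quickly that the $g^k$ have disjoint supports and the mass in the lemma is at least $1-1/k$.

The functions $g^k$ have disjoint supports and uniformly bounded $C^{1,\alpha}$ norms. Hence $\sum_kg^k$ is $C^{1,\alpha}$, and it is smooth away from $0$. Let $\Omega$ be the domain obtained from $D^0$ by using this graph near the origin. Then $\Omega$ is the image of $D^k$ under the map
$$(x,y)\longmapsto\Big(x,\ y+\zeta(y)\sum_{i>k}g^i(x)\Big),$$
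where $\zeta$ is a fixed cutoff equal to $1$ near $0$. This map is within $Ch_{k+1}^\alpha$ of the identity in $C^1$.

Fix $D^k$, and consider any sequence of maps tending to the identity in $C^1$. The ordered Neumann eigenvalues of the images of $D^k$ converge to those of $D^k$, by min--max. By compactness of $H^1(D^k)\subset L^2(D^k)$, the pulled-back normalized eigenfunctions of a given index have a subsequence converging in $L^2$ to a normalized eigenfunction of $D^k$. Lemma \ref{L:insert} applies to the whole eigenspace of $E^k$. Consequently, if $h_{k+1}$ is small enough in terms of $D^k$, then $\Omega$ has a normalized eigenfunction $\phi_k$ with
$$\tfrac13\le\lambda_kh_k\le2,\qquad\int_{B(0,20r_k)}\phi_k^2\ge1-\frac2k ,$$
whatever the later choices are. We impose this condition on $h_{k+1}$ at every step. Since $\delta'>\delta$, we have $20r_k\le\lambda_k^{-\delta}$ for large $k$, and the theorem follows. \qed

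\end{document}
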